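\documentclass[12pt]{article}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ES}{\mathrm{ES}}
\providecommand{\eps}{\epsilon}

\title{On convex polytopes in space and nets of secants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every set of $2^{O(n^{3/4}\log n)}$ points in general position in $\R^3$
contains $n$ points in convex position.
This is a power saving in the exponent for the Erd\H{o}s--Szekeres problem in every dimension $d\geq 3$;
the best earlier bound known to us is $2^{O(n/\log_{(5)}n)}$, due to Pohoata and Zakharov.
The main tool is a net that consists of boundedly many secant lines.
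Its existence follows from a Helly-type property together with a bound on a VC dimension.
As an application, we improve the positive fraction Erd\H{o}s--Szekeres theorem in space.
\end{abstract}

\section{Introduction}

Erd\H{o}s and Szekeres showed in 1935 that a large set of points in general position
always has a large subset in convex position~\cite{ES35}.
Their paper is one of the origins of Ramsey theory,
and the quantitative side of their theorem has been studied ever since;
see the survey~\cite{MS00}.

A set in $\R^d$ is in {\em general position} if no $d+1$ of its points lie on a hyperplane.
It is in {\em convex position} if each of its points is a vertex of its convex hull.
Let $\ES_d(n)$ be the least $N$ such that every set of at least $N$ points in general position in $\R^d$
has $n$ points in convex position.

To see why space should differ from the plane,
imagine many small clusters of points, lined up from left to right.
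We would like to take a long convex arc from each cluster,
so that the union of the arcs is in convex position.
For this, the lines spanned by an arc must miss the convex hull of the other arcs.
In the plane, such a line may well separate the clusters on its left from those on its right.
In space it has room to pass above or below all of them.

Our concern is how much this extra room is worth.
Specifically, is $\ES_3(n)\leq 2^{n^{1-c}}$ for some $c>0$ and all large $n$?
We show that the answer is yes, for every $c<1/4$.

\subsubsection*{Convex position}

In the plane, Erd\H{o}s and Szekeres proved that
$2^{n-2}+1\leq \ES_2(n)\leq\binom{2n-4}{n-2}+1$~\cite{ES35,ES60}.
Suk showed that $\ES_2(n)=2^{n+o(n)}$~\cite{Suk17},
and Holmsen, Mojarrad, Pach, and Tardos refined the error term~\cite{HMPT20}.

In higher dimensions, a generic projection shows that $\ES_d(n)\leq\ES_{d-1}(n)$.
For a long time the known upper bounds were exponential in $n$,
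and Morris and Soltan conjectured that exponential growth is the truth~\cite{MS00}.
K\'arolyi and Valtr proved the lower bound $\ES_d(n)\geq 2^{\Omega(n^{1/(d-1)})}$~\cite{KV03}.
A conjecture attributed to F\"uredi says that this is the right order of the exponent (see~\cite{PZ}).
Pohoata and Zakharov~\cite{PZ} disproved the conjecture of Morris and Soltan by showing that
$\ES_3(n)=2^{o(n)}$.
Their argument gives
\[\ES_3(n)\leq 2^{O(n/\log_{(5)}n)},\]
where $\log_{(5)}$ is the five times iterated logarithm.
To our knowledge, no bound of the form $2^{n^{1-c}}$ was known in any fixed dimension.

The proof in~\cite{PZ} follows the picture above.
Its main loss comes from general hypergraph Ramsey theorems,
which are used to select clusters that can be combined.
Such theorems are much more efficient for objects with a short algebraic description~\cite{CFPSS14}.
A cluster, however, is an arbitrary large set of points, and has no such description.

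\subsubsection*{Nets}

We obtain a short description of a cluster from a net, loosely in the spirit of the work of Moran and Yehudayoff
on weak $\eps$-nets~\cite{MY20}.
They pierce all heavy convex sets with boundedly many points,
although convex sets have unbounded VC dimension.
They do so by passing to a simpler family, the half-spaces, and using two of its features:
very heavy half-spaces have a common point, by Helly's property,
and half-spaces have bounded VC dimension.

We use two analogous features in a setting where no measure is given.
The role of points is played by the secants of a cluster.
The role of half-spaces is played by certain partial orders on the cluster,
and heaviness is defined through the length of the longest chain.
The outcome is a list of $O(1)$ secants that represents the cluster in the rest of the proof.

\subsubsection*{Main results}

\begin{theorem}\label{thm:main}
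There is an absolute constant $K$ such that for all $d\geq3$ and $n\geq 2$,
\[\ES_d(n)\leq \max\bigl\{d+1,\;2^{K n^{3/4}\log n}\bigr\}.\]
\end{theorem}

In other words, $N$ points in general position in $\R^3$ always include
$\Omega\bigl((\log N/\log\log N)^{4/3}\bigr)$ points in convex position.
This falls short of F\"uredi's conjecture, which predicts $\Omega(\log^2N)$ points and remains open.

Positive fraction versions of the Erd\H{o}s--Szekeres theorem go back to B\'ar\'any and Valtr~\cite{BV98}.
A version in space, with polynomial dependence on $\ES_3$, appears in~\cite{PZ}.
Theorem~\ref{thm:main} gives the following bound.

\begin{corollary}[Positive fraction]\label{cor:fraction}
Let $n\geq 4$, and let $X\subset\R^3$ be a finite set in general position with $|X|\geq\ES_3(n)$.
Then $X$ has $n$ disjoint subsets, each of size at least $2^{-O(n^{3/4}\log n)}|X|$,
such that every choice of one point from each subset is in convex position.
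\end{corollary}

\subsubsection*{Organization}

Section~\ref{sec:tools} fixes notation and recalls classical tools.
Section~\ref{sec:netIntro} describes the net,
and Section~\ref{sec:outline} divides the construction into three lemmas.
These four statements are proved in Sections~\ref{sec:net}--\ref{sec:caps},
and are combined in Section~\ref{sec:final}.
Section~\ref{sec:future} lists some open questions.

\subsection{Orientations and orders}\label{sec:tools}

For $x\in\R^3$ write $\hat x=(1,x)\in\R^4$.
The {\em orientation} $[x,y,u,v]\in\{+,-,0\}$ is the sign of $\det(\hat x,\hat y,\hat u,\hat v)$.
A {\em secant} of a set $C$ is an ordered pair $\ell=(x,y)$ of distinct points of $C$.
We also write $\ell$ for the line they span, and $[\ell,u,v]$ for $[x,y,u,v]$.
Simplices are closed and three-dimensional.
All constants, including those hidden in $O(\cdot)$ and $\Omega(\cdot)$, are absolute from now on.

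Two observations are used throughout.
First, the determinant is multilinear.
So if an orientation has the same nonzero value for all choices of vertices from given simplices,
then it has that value for all choices of points from them.

Second, fix two distinct points $x,y$ in two of the four slots.
The {\em view along $x,y$} is the plane $\R^4/\mathrm{span}(\hat x,\hat y)$,
in which a point $u$ is represented by the image of $\hat u$.
The orientation is then the sign of the $2\times2$ determinant of the other two points in this view.
Suppose that some points lie in an open half-plane of the view, bounded by a line through the origin.
On these points the relation ``the orientation is $+$'' is the order by angle, and so it is transitive.

We need three classical results.
The first two are from~\cite{ES35} and the third is from~\cite{Mirsky71}.

\begin{theorem}[Erd\H{o}s--Szekeres, Mirsky]\label{thm:classic}
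\
\begin{enumerate}[nosep]
\item A sequence of $h$ distinct reals has a monotone subsequence of length at least~$\sqrt h$.
\item Let $k,n\geq3$.
Consider a sequence of more than $\binom{k+n-4}{k-2}$ points in general position in the plane,
with strictly monotone first coordinates, and fix an orientation of the plane.
Then there is a subsequence of length $k$ all of whose triples are positively oriented,
or one of length $n$ all of whose triples are negatively oriented.
\item A partial order on $M$ elements with no chain of size at least $h$
has an antichain of size at least $M/h$.
\end{enumerate}
\end{theorem}

\subsection{The net}\label{sec:netIntro}

Let $U,V\subset\R^3$ be nonempty, with $|U|\leq 8$ and $|V|\leq4$. Write
\[x<_{U,V}y\quad\text{if}\quad [x,y,u,v]=+\ \text{ for all } u\in U,\ v\in V.\]
When this relation is transitive on a set $C$, we call it a {\em test order} on $C$.
Two points are comparable when the line through them passes on the same side of all segments from $U$ to $V$.

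\begin{lemma}[Net]\label{lem:net}
There are a positive integer $m$, divisible by $4$, and a constant $c_0>0$ with the following property.
Every finite $C\subset\R^3$ with $|C|\geq4$ has a list $\ell_1,\ldots,\ell_m$ of secants, possibly with repetitions, such that
every test order on $C$ in which at least $m/4$ of the pairs $\ell_j$ are comparable
has a chain of size at least $|C|^{c_0}$.
\end{lemma}

We call such a list a {\em net} for $C$.
The constants $m$ and $c_0$ are fixed for the rest of the paper.

\subsection{Outline of the construction}\label{sec:outline}

The first step finds about $\log N/\log\log N$ large clusters.
They are arranged in a sequence so that, as seen from each cluster,
all the later ones look like a single point.

\begin{lemma}[Sequence]\label{lem:seq}
There is a constant $K_1$ for which the following holds.
Let $r\geq2$, and let $X\subset\R^3$ be a set of $N\geq r^{K_1r}$ points in general position.
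Then there are disjoint sets $C_0,\ldots,C_{r+1}\subset X$ of size at least $N^{1/3}$,
simplices $\Delta_t\supset C_t$, points $p_t\in C_t$, nets $\ell_1(t),\ldots,\ell_m(t)$ for $C_t$,
and simplices $\Gamma_0,\ldots,\Gamma_r$, such that for all $j\in[m]$:
\begin{enumerate}[label=(\alph*),nosep]
\item For $t<b$, the simplex $\Delta_b$ is in the interior of $\Gamma_t$.
The vertices of $\Gamma_t$ together with $X$ are in general position.
\item For distinct $a,a'<t\leq r$, the orientation $[x,u,u',v]$ is constant and nonzero on
$\Delta_t\times\Delta_a\times\Delta_{a'}\times\Gamma_t$.
\item For $a<t\leq r$, the orientation $[\ell_j(t),u,v]$ is constant and nonzero on $\Delta_a\times\Gamma_t$.
\item For $a<a'<t\leq r+1$, the orientation $[\ell_j(t),p_a,p_{a'}]$ is nonzero and does not depend on $t$.
\end{enumerate}
\end{lemma}

The next two lemmas refer to such a sequence.
Put $q=p_{r+1}$, so that $q$ belongs to every $\Gamma_t$.
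The second step selects clusters so that, for each of them,
many secants of its net pass on the same side of all segments from an earlier selected cluster to $q$.

\begin{lemma}[Selection]\label{lem:select}
There is $S\subseteq[r]$ of size $\Omega(r^{1/3})$ such that for every $t\in S$,
at least $m/4$ indices $j$ have the property that
$[\ell_j(t),p_a,q]$ is the same for all $a\in S$ with $a<t$.
\end{lemma}

The third step uses the nets to take many vertices from each selected cluster.

\begin{lemma}[Caps]\label{lem:caps}
There is a constant $c_1>0$ for which the following holds when $N$ is large.
Let $S$ be as in Lemma~\ref{lem:select}, let $t\in S\setminus\{\min S\}$,
and let $k,n\geq3$ be integers with $n^k\leq N^{c_1}$.
Then either $C_t$ has $n$ points in convex position,
or there is $Y_t\subseteq C_t$ of size $k$ all of whose points are vertices of the convex hull of
$Y_t\cup\bigcup_{a\in S\setminus\{t\}}C_a$.
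\end{lemma}

Altogether we get about $r^{1/3}$ clusters, each of which contributes about $r$ points.

Several ingredients come from earlier work.
Combining caps from many clusters is the strategy of Suk~\cite{Suk17} and of Pohoata and Zakharov~\cite{PZ}.
The last part of the proof of Lemma~\ref{lem:caps} adapts the way the latter obtain caps from unbalanced cups and caps.
The proof of Lemma~\ref{lem:seq} starts with a polynomial same-type argument, as in~\cite{MiS20,BuV24}.
It continues with the Erd\H{o}s--Rado greedy process, with sign patterns counted
as by Conlon, Fox, Pach, Sudakov, and Suk~\cite{CFPSS14}.
The new ingredients are the net of secants and the selection lemma.

\section{Proof of the net lemma}\label{sec:net}

We use the following standard facts on set systems of VC dimension at most $v$
(see~\cite[Chapter~10]{Mat02}).
The dual system has VC dimension less than $2^{v+1}$.
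For every distribution on the ground set, some set of $O_{v,\eps}(1)$ elements
meets all members of measure at least $\eps$~\cite{HW87}.
For every distribution and every $m\geq m_0(v,\eps)$, some list of $m$ elements
approximates the measure of all members to within $\eps$~\cite{VC71}.

In~\cite{MY20} the net is built by repeatedly conditioning a given measure.
Here we must first produce a measure.
We do so by duality, in the manner of Alon and Kleitman~\cite{AK92}.

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Let $E$ be the set of unordered pairs from $C$.
Associate with each test order on $C$ the set $F\subseteq E$ of its incomparable pairs.

\medskip\noindent
\underline{The VC dimension is bounded:}
Order each pair arbitrarily as $(x,y)$, and represent it by $\hat x\wedge\hat y\in\R^6$.
For fixed $u,v$, the determinant $\det(\hat x,\hat y,\hat u,\hat v)$ is a linear function of this vector.
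Hence each $F$ is a Boolean combination of at most $64$ half-spaces of $\R^6$.
So the sets $F$, their complements, and the dual systems all have VC dimension at most an absolute constant $v$.
Let $s$ be the bound on the size of a $\frac18$-net in VC dimension $v$, and put $c_0=1/(2s)$.
Call $F$ {\em heavy} if it comes from a test order with no chain of size at least $|C|^{c_0}$.

\medskip\noindent
\underline{Every $s$ heavy sets intersect:}
Apply Mirsky's theorem to the first order,
then to the second order restricted to the resulting antichain, and so on.
After $s$ steps we have a common antichain of size at least $|C|^{1-sc_0}=\sqrt{|C|}\geq2$.
Any pair from it lies in all $s$ sets.

\medskip\noindent
\underline{There is a bounded net:}
We claim that some distribution $\sigma$ on $E$ satisfies $\sigma(F)\geq 7/8$ for every heavy $F$.
Otherwise, the minimax theorem gives a distribution on the finitely many heavy sets
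under which every $e\in E$ is missed with probability more than $1/8$.
A $\frac18$-net for the dual system then consists of at most $s$ heavy sets
such that every $e$ is missed by one of them.
This contradicts the previous paragraph.

Let $m\geq m_0(v,\frac1{16})$ be a multiple of $4$,
and take a list of $m$ pairs that approximates $\sigma$ to within $\frac1{16}$.
Every heavy set contains at least $13m/16$ of the listed pairs.
So a test order with no chain of size at least $|C|^{c_0}$ has fewer than $m/4$ comparable listed pairs.
\end{proof}

\section{Proof of the sequence lemma}\label{sec:seq}

We start from the partition theorem of Matou\v{s}ek~\cite{Mat92}, in the following form.

\begin{theorem}[Matou\v{s}ek]\label{thm:partition}
Let $X$ be a set of $N$ points in general position in $\R^3$, and let $4\leq s<N$.
Then $X$ can be partitioned into $R$ classes, of sizes between $s$ and $2s$,
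each contained in an open region bounded by at most four planes,
so that every plane meets $O(R^{2/3})$ of the regions.
\end{theorem}

We also use the deletion method.
For fixed $k$ and $0<\delta\leq1$, a $k$-uniform hypergraph with $R$ vertices and $O(R^{k-\delta})$ edges
has an independent set of size $\Omega(R^{\delta/(k-1)})$.
To find one, sample a random set of that order of size and delete a vertex from each edge inside it.

\begin{proof}[Proof of Lemma~\ref{lem:seq}]
By taking $K_1$ large we may assume that $N$ is large.
Apply Theorem~\ref{thm:partition} with $s=\lceil\sqrt N\rceil$, so that $R=\Theta(\sqrt N)$.
Inside each region, choose a polytope with $O(1)$ facets that contains the class.
Triangulate it, and keep a simplex $\Delta$ that contains a constant fraction of the class.
Call this part of the class a {\em cluster}; it has at least $N^{1/3}$ points.
Enlarging the simplices slightly within their regions, we may assume that all their vertices are in general position.
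Fix a net and a representative point for each cluster.

\subsubsection*{Removing coincidences}

Suppose that a plane meets four of the simplices.
By multilinearity, the orientation takes both signs on quadruples of their vertices.
It therefore takes opposite signs on two quadruples that differ in a single vertex.
So a plane through vertices of three of the simplices meets the fourth.
There are $O(R^3)$ planes of this kind, and hence $O(R^{3+2/3})$ such quadruples of simplices.
By deletion, we keep $T=\Omega(R^{1/9})$ clusters so that
\begin{equation}\label{eq:four}
\text{no plane meets four of the simplices.}
\end{equation}

Next let $\ell$ be a secant in the net of one of these clusters.
The planes that contain $\ell$ form a circle.
Those that meet the simplex of another given cluster form a closed arc, possibly the whole circle.
By~\eqref{eq:four}, each plane belongs to at most two of these arcs.
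Orient the circle and mark the starting point of each arc (any point, for the whole circle).
If two arcs intersect, then one contains the marked point of the other.
So at most $T$ pairs of arcs intersect.
Over all nets, this gives at most $mT^2$ triples of clusters.
By deletion, we keep $\Omega(\sqrt T)=\Omega(N^{1/36})$ clusters so that
\begin{equation}\label{eq:three}
\text{no plane containing a net secant of a cluster meets the simplices of two other clusters.}
\end{equation}

\subsubsection*{The greedy process}

Call the remaining clusters {\em candidates}.
For $t=0,1,\ldots,r$ we do the following.

Remove any candidate and name it $C_t$.
Consider the planes through a secant $\ell_j(t)$ and a vertex of some $\Delta_a$ with $a<t$.
Consider also the planes through three vertices, one from each of $\Delta_t,\Delta_a,\Delta_{a'}$, for distinct $a,a'<t$.
These planes are well defined by~\eqref{eq:three} and by general position, and there are $O(r^2)$ of them.
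Clip their arrangement to a large simplex and triangulate it into $O(r^6)$ simplices.
Let $\Gamma$ be the one that contains the most representatives of candidates.
By~\eqref{eq:four}, the four facet planes of $\Gamma$ meet the simplices of at most $12$ candidates.
Keep only the candidates whose simplices are in the interior of $\Gamma$.
Let $\Gamma_t$ be a generic simplex inside the interior of $\Gamma$
that still contains these simplices in its interior.
None of the planes above meets $\Gamma_t$.

Now classify each candidate, with net $\ell_1,\ldots,\ell_m$,
by the orientations $[\ell_j,p_a,p_{a'}]$ for all $j\in[m]$ and $a<a'\leq t$.
For each $j$ these are the signs of $O(r^2)$ fixed linear functions at a point of $\R^6$,
and they are nonzero by~\eqref{eq:three}.
There are thus $O(r^{12})$ possibilities for each $j$, and $r^{O(1)}$ classes in all.
Keep the largest class.

Each round discards at most $13$ candidates and retains an $r^{-O(1)}$ fraction of the rest.
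If $K_1$ is large enough, a candidate survives all $r+1$ rounds, and we name it $C_{r+1}$.

\subsubsection*{Verification}

Items (a) and (d) hold by construction.
For (b), let $x,u,u'$ be vertices of $\Delta_t,\Delta_a,\Delta_{a'}$, and let $v\in\Gamma_t$.
The plane through $x,u,u'$ misses $\Gamma_t$, so $[x,u,u',v]=[x,u,u',p_{r+1}]$.
By~\eqref{eq:four} and connectedness, this equals $[p_t,p_a,p_{a'},p_{r+1}]\neq0$.
Multilinearity extends the equality from vertices to all points.
For (c), in the same way $[\ell_j(t),u,v]=[\ell_j(t),u,p_{r+1}]$ for every vertex $u$ of $\Delta_a$.
By~\eqref{eq:three}, this equals $[\ell_j(t),p_a,p_{r+1}]\neq0$.
\end{proof}

\section{Proof of the selection lemma}\label{sec:select}

The proof rests on two claims.
The first says that each index $j$ defines a partial order on a constant fraction of the clusters.

\begin{claim}\label{cl:order}
There are $I\subseteq[r]$ of size at least $r/8^m$ and signs $e_1,\ldots,e_m$ such that each relation
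\[R_j=\bigl\{(a,t)\in I^2:\ a<t,\ [\ell_j(t),p_a,q]=e_j\bigr\}\]
is transitive.
\end{claim}

\begin{proof}
Transitivity passes to subsets.
So it suffices to treat a single $j$, starting from any $I\subseteq[r]$ and losing a factor of $8$.

For distinct $a,a'\in\{0,\ldots,r\}$ let $\langle a,a'\rangle=[\ell_j(r+1),p_a,p_{a'}]$.
Keep at least half of $I$ so that $\langle0,a\rangle$ is the same for all $a\in I$.
The points $p_a$ with $a\in I$ now lie in an open half-plane of the view along $\ell_j(r+1)$.
Hence $\langle a,a'\rangle=+$ defines a linear order $a\prec a'$ on $I$.

Fix $t\in I$, and let $I_t=\{a\in I:a<t\}$.
By item (d), in the view along $\ell_j(t)$ the points $p_a$ with $a\in I_t$
also lie in an open half-plane, and their order by angle is $\prec$.
The two sets
\[P^{\pm}(t)=\bigl\{a\in I_t:[\ell_j(t),p_a,q]=\pm\bigr\}\]
are cut out by a line through the origin of this view.
So one is an initial segment of $(I_t,\prec)$, and the other is the complementary final segment.
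The same is true of the two sets $\{a\in I_t:a\prec t\}$ and $\{a\in I_t:a\succ t\}$.
Any two initial segments are nested.
Hence there is a sign $e$ for which one of the following holds:
\begin{enumerate}[label=(\roman*),nosep]
\item $P^e(t)$ is an initial segment, and all its elements are $\prec t$;
\item $P^e(t)$ is a final segment, and all its elements are $\succ t$.
\end{enumerate}
Keep at least a quarter of the indices $t$, with the same sign $e$ and the same case, and put $e_j=e$.

Suppose that $a,t,t'$ were kept, with $a\in P^e(t)$ and $t\in P^e(t')$.
In case (i) we have $a\prec t$, and $P^e(t')$ is an initial segment of $I_{t'}$ that contains $t$.
So $a\in P^e(t')$.
Case (ii) is symmetric.
\end{proof}

The secants in a net need not pass through a common point.
The second claim says that, as far as the earlier clusters can tell, they do.

\begin{claim}\label{cl:model}
For each $t\in[r]$ there are vectors $w_0,\ldots,w_{t-1}\in\R^2$
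and pairwise linearly independent linear functions $f_1,\ldots,f_m$ on $\R^2$
such that the sign of $f_j(w_a)$ is $[\ell_j(t),p_a,q]$, for all $j\in[m]$ and $a<t$.
\end{claim}

\begin{proof}
Let $w_a$ be the image of $p_a$ in the view along $p_t,q$, and let $\chi(a,a')=[p_t,p_a,p_{a'},q]$.

For pairwise independent vectors in the plane,
the set of nowhere zero sign patterns of linear functions depends only on the signs $\chi$ of their determinants.
Indeed, rotate the kernel of a function until it first hits one of the vectors, say the one with index $a_0$.
This shows that off $a_0$ the pattern is $\chi(a_0,\cdot)$ or $-\chi(a_0,\cdot)$.
Conversely, each such pattern, with either sign at $a_0$,
is realized by a nonempty open set of linear functions.

Write $\ell_j(t)=(x,y)$.
The map $z\mapsto\det(\hat x,\hat y,z,\hat q)$ is a linear function on the view along $x,q$.
By item (c), it vanishes on none of the images of $p_0,\ldots,p_{t-1}$.
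By item (b), these images have the same determinant signs $\chi$ as $w_0,\ldots,w_{t-1}$.
So its sign pattern is realized on the $w_a$ by a nonempty open set of functions.
Choose $f_j$ generically from this set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Take $I$ from Claim~\ref{cl:order}.
By reversing the secant $\ell_j(t)$ for all $t$ when necessary, we may assume that every $e_j$ is $+$.
For each $t\in I$ take the vectors and functions of Claim~\ref{cl:model}.
Thus, for $a<t$ in $I$, we have $(a,t)\in R_j$ exactly when $f_j(w_a)>0$.

\medskip\noindent
\underline{Two secants suffice:}
Fix $t$.
The kernels of $f_1,\ldots,f_m$ are $m$ distinct points of the projective line, which is a circle.
Going around the circle, mark every $(m/4)$-th kernel, and call the four corresponding indices {\em marked} for $t$.
Each of the two closed arcs between two marked kernels contains at least $m/4$ kernels.

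Suppose that for two marked indices $j,j'$, each of $f_j$ and $f_{j'}$ has constant sign on some set of vectors $w_a$.
Choose signs so that $\pm f_j$ and $\pm f_{j'}$ are positive there.
All their nonzero nonnegative combinations are then positive there as well,
and the kernels of these combinations fill one of the two arcs.
So at least $m/4$ of the functions have constant sign on that set.
It therefore suffices to find $S$ such that, for each $t\in S$,
two marked functions have constant sign on $\{w_a:a\in S,\ a<t\}$.

\medskip\noindent
\underline{Three related orders:}
Among four pairwise independent vectors in a plane, one is a positive combination of two others.
Indeed, if this fails for the first three, then they span the plane positively,
and the fourth lies between two of them.
So for each $t$ there are distinct marked indices $\alpha,\beta,\gamma$
such that $f_\beta$ is a positive combination of $f_\alpha$ and $f_\gamma$.
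Pass to $I'\subseteq I$ of size at least $|I|/m^3$ on which the triple $(\alpha,\beta,\gamma)$ is the same.
On $I'$ we have
\begin{equation}\label{eq:sandwich}
R_\alpha\cap R_\gamma\ \subseteq\ R_\beta\ \subseteq\ R_\alpha\cup R_\gamma .
\end{equation}

\medskip\noindent
\underline{Choosing $S$:}
Let $h=\lfloor|I'|^{1/3}\rfloor=\Omega(r^{1/3})$.
Apply Mirsky's theorem to the partial order $R_\alpha\cap R_\beta$.
If it has a chain $S$ of size $h$, then all pairs $a<t$ in $S$ have $f_\alpha(w_a)>0$ and $f_\beta(w_a)>0$, as needed.

Otherwise it has an antichain of size $h^2$.
Inside this antichain, $R_\gamma$ has a chain or an antichain $S$ of size $h$.
Suppose that $S$ is a chain.
A pair of $S$ in $R_\alpha$ would be in $R_\beta$ by~\eqref{eq:sandwich}, which is impossible.
So all pairs have $f_\gamma(w_a)>0$ and $f_\alpha(w_a)<0$.
Suppose that $S$ is an antichain.
A pair of $S$ in $R_\beta$ would be in $R_\alpha$ by~\eqref{eq:sandwich}, which is again impossible.
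So all pairs have $f_\gamma(w_a)<0$ and $f_\beta(w_a)<0$.
\end{proof}

\section{Proof of the cap lemma}\label{sec:caps}

The convex hull of the other selected clusters is complicated, so the net cannot be applied to it directly.
We first show that two earlier clusters and the simplex $\Gamma_t$ account for all of it.

\begin{proof}[Proof of Lemma~\ref{lem:caps}]
Let $A=\{a\in S:a<t\}$, which is nonempty and does not contain $0$.

\subsubsection*{A long chain}

Let $\ell_j(t)=(x,y)$ be one of the secants given by Lemma~\ref{lem:select}.
The orientation $[x,y,p_a,q]$ is the same for all $a\in A$,
so the points $p_a$ lie in an open half-plane of the view along $x,q$.
Let $a',a''\in A$ be the first and last of them by angle (they coincide if $|A|=1$).
Let $U$ be the set of vertices of $\Delta_{a'}$ and $\Delta_{a''}$, and let $V$ be the set of vertices of $\Gamma_t$.

The relation $<_{U,V}$ is a test order on $C_t$.
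Indeed, fix $u\in U$ and $v\in V$.
By item (b), the orientation $[z,u,p_0,v]$ is the same for all $z\in C_t$.
So $C_t$ lies in an open half-plane of the view along $u,v$,
and the relation $[z,z',u,v]=+$ is transitive on $C_t$.
An intersection of transitive relations is transitive.

By item (c), each of the secants given by Lemma~\ref{lem:select} is a comparable pair in this order.
There are at least $m/4$ of them.
Lemma~\ref{lem:net} therefore gives a chain $y_1<_{U,V}\cdots<_{U,V}y_h$ in $C_t$ with $h\geq N^{c_0/3}$.

We claim that
\begin{equation}\label{eq:all}
[y_i,y_{i'},u,v]=+\qquad\text{for all } i<i',\quad u\in\bigcup_{a\in A}\Delta_a,\quad v\in\Gamma_t.
\end{equation}
For $u\in\Delta_{a'}\cup\Delta_{a''}$ this follows from multilinearity.
Let $u\in\Delta_a$ for another $a\in A$.
By the choice of $a',a''$ and by item (b),
\[[y_i,p_{a'},u,v]=[y_i,u,p_{a''},v]=[y_i,p_{a'},p_{a''},v]\neq0.\]
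By Cramer's rule, in the view along $y_i,v$ the image of $u$ is a positive combination of the images of $p_{a'}$ and $p_{a''}$.
The map $z\mapsto\det(\hat y_i,\hat y_{i'},z,\hat v)$ is a linear function on this view,
and it is positive at both of these images.
This proves~\eqref{eq:all}.

\subsubsection*{A common center of projection}

Let $v,v'$ be two vertices of $\Gamma_t$.
Take a plane through them that contains no $y_i$, and keep the points on its more popular side.
These are linearly ordered by angle in the view along $v,v'$, with no ties by item (a).
Pass to a monotone subsequence.
Doing this for all six pairs of vertices leaves at least $h^{1/64}/2$ points.
For $c_1=c_0/200$ and large $N$, this is at least $N^{c_1}$.
We keep the names $y_1,y_2,\ldots$ for the remaining points.
Now $[y_i,y_{i'},v,v']$ does not depend on the pair $i<i'$.

By~\eqref{eq:all}, the four vertices of $\Gamma_t$ lie in an open half-plane of the view along $y_i,y_{i'}$.
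Their order by angle is the same for all $i<i'$.
Let $v^*$ be the last one, so that $[y_i,y_{i'},v,v^*]=+$ for the other three vertices $v$.
The same then holds for every $v$ in the interior of $\Gamma_t$, which contains all later clusters.
Together with~\eqref{eq:all}, this gives
\begin{equation}\label{eq:side}
[y_i,y_{i'},z,v^*]=+\qquad\text{for all } i<i' \text{ and all } z\in\bigcup_{a\in S\setminus\{t\}}C_a.
\end{equation}

\subsubsection*{Cups and caps}

Fix one point $z_0$ as in~\eqref{eq:side}.
In the view along $z_0,v^*$, the points $y_i$ lie in an open half-plane and appear in order of angle.
So there are linear coordinates $(\xi_0,\xi_1,\xi_2)$ on $\R^4/\mathrm{span}(\hat v^*)$
in which $z_0$ is $(0,0,1)$ and $\xi_0$ is positive on all the $y_i$.
Map each $y_i$ to the point $(\xi_1/\xi_0,\xi_2/\xi_0)$ of the plane.
The images have strictly monotone first coordinates.
For a suitable orientation of the plane, the orientation of a triple of images is $[y_i,y_{i'},y_{i''},v^*]$,
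which is nonzero by item (a).

We have at least $N^{c_1}\geq n^k>\binom{k+n-4}{k-2}$ points, so part 2 of Theorem~\ref{thm:classic} applies.
It gives a subsequence $Y$ in which $[y_i,y_{i'},y_{i''},v^*]$ has the same sign $e$ for all $i<i'<i''$,
where either $e=-$ and $|Y|=n$, or $e=+$ and $|Y|=k$.

Let $y,y'$ be consecutive in $Y$.
A cyclic shift of three arguments does not change the orientation,
so $[y,y',z,v^*]=e$ for every other $z\in Y$, whether it comes before or after them.
Hence the plane through $y,y',v^*$ has the rest of $Y$ strictly on one side,
and $y,y'$ are vertices of the convex hull of $Y$.
If $e=-$, we have found $n$ points in convex position.
If $e=+$, then by~\eqref{eq:side} all the other selected clusters lie strictly on that same side,
and we take $Y_t=Y$.
\end{proof}

\section{Proof of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
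A generic projection to $\R^3$ maps a set of more than $d$ points in general position in $\R^d$
to a set in general position.
A set whose image is in convex position is itself in convex position.
So we may assume that $d=3$.
Since $\ES_3(n)$ is finite for every $n$, we may also assume that $n$ is large.

Let $r=\lceil n^{3/4}\rceil$ and $k=K_2r$, where $K_2$ is a large integer constant.
Let $X$ be a set of $N\geq n^{K_3r}$ points in general position, where $K_3=\max\{K_1,K_2/c_1\}$.
Then $N\geq r^{K_1r}$ and $n^k\leq N^{c_1}$.
Apply Lemmas~\ref{lem:seq} and~\ref{lem:select},
and then apply Lemma~\ref{lem:caps} to every $t\in S\setminus\{\min S\}$.
If some $C_t$ has $n$ points in convex position, we are done.
Otherwise, the union of the sets $Y_t$ is in convex position, and its size is
\[(|S|-1)\,k=\Omega(K_2\,r^{4/3})=\Omega(K_2\,n).\]
This is at least $n$ when $K_2$ is large enough.
\end{proof}

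For the corollary we use the same-type lemma with the bound of Bukh and Vasileuski~\cite{BuV24}.
Let $X_1,\ldots,X_T\subset\R^3$ be disjoint finite sets whose union is in general position.
The lemma gives subsets $Z_i\subseteq X_i$ with $|Z_i|=\Omega(T^{-9}|X_i|)$ such that
the orientation of four points from distinct sets $Z_i$ depends only on the sets they come from.

\begin{proof}[Proof of Corollary~\ref{cor:fraction}]
Split $X$ into $T=\ES_3(n)$ nearly equal parts, and apply the same-type lemma.
Pick one point from each $Z_i$.
Some $n$ of these points are in convex position.
For a set in general position, convex position is determined by the orientations of its quadruples.
So the corresponding $n$ sets $Z_i$ are as required, and each has size $\Omega(T^{-10}|X|)$.
\end{proof}

\section{Future research}\label{sec:future}

We now know that $\log\ES_3(n)$ lies between $\Omega(n^{1/2})$ and $O(n^{3/4}\log n)$.
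The main question is to find the right exponent.
One place to look for an improvement is Lemma~\ref{lem:select}, which keeps only about $r^{1/3}$ of the $r$ clusters.
A construction that combines $r^{1-o(1)}$ clusters would match the bound of K\'arolyi and Valtr
up to a factor of $n^{o(1)}$ in the exponent.

Our bound does not improve as the dimension grows.
It would be interesting to show that $\ES_d(n)\leq2^{n^{\eps_d}}$ for large $n$, with $\eps_d\to0$.
A natural approach is to let each cluster contribute a polytope of higher dimension instead of a planar cap.
This seems to call for nets of flats in place of nets of secants.

Finally, the proof of Lemma~\ref{lem:net} uses only the VC dimension of the test orders and Mirsky's theorem.
Such nets may therefore be useful in other Ramsey problems
in which a large set has to be treated as a single object of bounded complexity.

\begin{thebibliography}{99}

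\bibitem{AK92}
N.~Alon and D.~J. Kleitman.
Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem.
{\em Adv. Math.}, 96:103--112, 1992.

\bibitem{BV98}
I.~B\'ar\'any and P.~Valtr.
A positive fraction Erd\H{o}s--Szekeres theorem.
{\em Discrete Comput. Geom.}, 19:335--342, 1998.

\bibitem{BuV24}
B.~Bukh and A.~Vasileuski.
New bounds for the same-type lemma.
{\em Electron. J. Combin.}, 31, 2024.

\bibitem{CFPSS14}
D.~Conlon, J.~Fox, J.~Pach, B.~Sudakov, and A.~Suk.
Ramsey-type results for semi-algebraic relations.
{\em Trans. Amer. Math. Soc.}, 366:5043--5065, 2014.

\bibitem{ES35}
P.~Erd\H{o}s and G.~Szekeres.
A combinatorial problem in geometry.
{\em Compositio Math.}, 2:463--470, 1935.

\bibitem{ES60}
P.~Erd\H{o}s and G.~Szekeres.
On some extremum problems in elementary geometry.
{\em Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.}, 3--4:53--62, 1960/61.

\bibitem{HW87}
D.~Haussler and E.~Welzl.
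$\eps$-nets and simplex range queries.
{\em Discrete Comput. Geom.}, 2:127--151, 1987.

\bibitem{HMPT20}
A.~F. Holmsen, H.~N. Mojarrad, J.~Pach, and G.~Tardos.
Two extensions of the Erd\H{o}s--Szekeres problem.
{\em J. Eur. Math. Soc.}, 22:3981--3995, 2020.

\bibitem{KV03}
G.~K\'arolyi and P.~Valtr.
Point configurations in $d$-space without large subsets in convex position.
{\em Discrete Comput. Geom.}, 30:277--286, 2003.

\bibitem{Mat92}
J.~Matou\v{s}ek.
Efficient partition trees.
{\em Discrete Comput. Geom.}, 8:315--334, 1992.

\bibitem{Mat02}
J.~Matou\v{s}ek.
{\em Lectures on Discrete Geometry}.
Springer, 2002.

\bibitem{Mirsky71}
L.~Mirsky.
A dual of Dilworth's decomposition theorem.
{\em Amer. Math. Monthly}, 78:876--877, 1971.

\bibitem{MiS20}
M.~Mirzaei and A.~Suk.
A positive fraction mutually avoiding sets theorem.
{\em Discrete Math.}, 343, 2020.

\bibitem{MY20}
S.~Moran and A.~Yehudayoff.
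On weak $\eps$-nets and the Radon number.
{\em Discrete Comput. Geom.}, 64:1125--1140, 2020.

\bibitem{MS00}
W.~Morris and V.~Soltan.
The Erd\H{o}s--Szekeres problem on points in convex position -- a survey.
{\em Bull. Amer. Math. Soc.}, 37:437--458, 2000.

\bibitem{PZ}
C.~Pohoata and D.~Zakharov.
Convex polytopes from fewer points.
arXiv:2208.04878, 2022.

\bibitem{Suk17}
A.~Suk.
On the Erd\H{o}s--Szekeres convex polygon problem.
{\em J. Amer. Math. Soc.}, 30:1047--1053, 2017.

\bibitem{VC71}
V.~N. Vapnik and A.~Ya. Chervonenkis.
On the uniform convergence of relative frequencies of events to their probabilities.
{\em Theory Probab. Appl.}, 16:264--280, 1971.

\end{thebibliography}

\end{document}
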